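\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{Failure of one-dimensional symmetry for monotone solutions of fully nonlinear Allen--Cahn equations.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sign}{sign}
\newcommand{\proof}{\noindent{\em Proof.} }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}
\maketitle

\begin{abstract}
De Silva and Savin proved De Giorgi's conjecture in the plane for uniformly elliptic equations $F(D^2u)+f(u)=0$ that have the same planar front in all directions. We show that it is false in every dimension $N\geq 3$, even when $f(u)=u-u^3$ and $F$ acts as the Laplacian on all functions of one variable. For $N\geq5$ we also give a counterexample in which $F$ is homogeneous and $u\to\pm1$ as $x_N\to\pm\infty$.
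\end{abstract}

\section{Introduction}

Some of the symmetry theorems for the Allen--Cahn equation
\begin{equation}\label{AC}
\Delta u+u-u^3=0\quad\mbox{in }\R^N
\end{equation}
make no use of its energy. The main example is Gibbons' conjecture, proved in \cite{BBG,BHM,F}: a bounded solution that tends to $\pm1$ as $x_N\to\pm\infty$, uniformly in the other variables, depends on $x_N$ only. It can be obtained by sliding, and for this reason Birindelli and Demengel \cite{BD} and Farina and Valdinoci \cite{FV} were able to extend it to fully nonlinear operators, in all dimensions.

De Giorgi's conjecture replaces the uniform limits by the condition $\partial_Nu>0$, and asserts that the level sets are hyperplanes when $N\le8$. It was proved by Ghoussoub and Gui \cite{GG} for $N=2$, by Ambrosio and Cabr\'e \cite{AC} for $N=3$, and by Savin \cite{S2} for $N\le8$ under the pointwise condition
\begin{equation}\label{lim}
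\lim_{x_N\to\pm\infty}u(x',x_N)=\pm1 .
\end{equation}
Del Pino, Kowalczyk and Wei \cite{DKW} found a counterexample for $N\geq9$. Condition (\ref{lim}) has recently been removed for $N=4$ in \cite{CFFFS,LLW}, and the preprint \cite{O} announces its removal for all $N\le8$.

It is natural to ask how much of this survives for the equation
\begin{equation}\label{eq}
F(D^2u)+u-u^3=0\quad\mbox{in }\R^N,
\end{equation}
with $F$ uniformly elliptic. De Silva and Savin \cite{DSS} proved that for $N=2$ the conjecture holds for every such $F$, with no further regularity, provided that one increasing profile from $-1$ to $1$ solves the equation in all directions. To our knowledge the question has remained open for $3\le N\le8$.

We answer it here in the negative. The operators we use coincide with the Laplacian on all functions of one variable, so they satisfy the hypothesis of \cite{DSS}. The main result, Theorem \ref{th1}, is the following.
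\begin{quote}
{\em For every $N\geq3$ there is such an operator for which (\ref{eq}) has a smooth solution with $|u|<1$ and $\partial_Nu>0$, none of whose level sets is a hyperplane.}
\end{quote}
Hence the fully nonlinear De Giorgi conjecture is true if and only if $N\le2$. In Theorem \ref{th2} we show that, for $N\geq5$, it stays false if one also requires (\ref{lim}) and the homogeneity of $F$. That operator belongs to the class of \cite{BD}, so the uniformity of the limits cannot be dropped there even in dimensions $5$ to $8$.

The central step towards Theorem \ref{th1} is a statement in the plane which is false for the Laplacian.

\begin{prop}\label{stable}
For $N=2$ there are a uniformly elliptic $F$, equal to the Laplacian on functions of one variable, and a smooth solution $U:\R^2\to(-1,1)$ of (\ref{eq}) which is stable and not one-dimensional. Stable means that $F$ is smooth near each matrix $D^2U(x)$ and that the linearized equation has a positive solution.
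\end{prop}

The function $U$ is close to one of the solutions of (\ref{AC}) with two nearly parallel interfaces found by del Pino, Kowalczyk, Pacard and Wei \cite{DKPW}. These are unstable. However, in suitable variables and in the two wedges where $U$ is close to $1$, the function $1-U$ is essentially a multiple of $e^{-|y|}\cosh x$, which solves the wave equation. Adding a multiple of $\partial_{xx}-\partial_{yy}$ to the operator in these wedges has almost no effect on $U$, but it makes the linearization strictly stable. This can be done with an operator that does not depend on the point, because in the wedges the point can be read from the Hessian. We then weaken the added term on a compact set until the linearization has a decaying positive solution $\phi$, and we move slowly in the direction $\phi$ as a third variable increases.

Some of the ideas have precedents. Prescribing an operator on the set of Hessians of a given function is the method of Nadirashvili and Vl\u adu\c t \cite{NV}. The passage from a stable solution to a monotone one in the next dimension was carried out for minimizers by Jerison and Monneau \cite{JM}, by a different argument. Among related equations, the closest counterexamples we know are those of Lu, Wang, Wei and Wu \cite{LWWW} for an anisotropic equation in divergence form. They are stable in $\R^4$ and monotone in $\R^5$.

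Our operators are only Lipschitz continuous. In this respect we mention that Savin \cite{S1} obtained one-dimensional symmetry for monotone solutions of fully nonlinear equations satisfying (\ref{lim}) when the zero set is flat, lies on one side of a hyperplane, or is Lipschitz. Theorem \ref{th2} shows that the last of these statements needs some smoothness of $F$; to the best of our recollection, \cite{S1} assumes $F\in C^1$ at that point. We make no claim about smooth, convex or rotation invariant operators, nor about solutions satisfying (\ref{lim}) when $N=3,4$.

\section{Assumptions and known results}

Let $S_N$ be the space of symmetric $N\times N$ matrices, with scalar product $M:P=\tr(MP)$. We consider operators $F:S_N\to\R$ such that
\begin{itemize}
\item[(H1)] $a\tr P\le F(M+P)-F(M)\le A\tr P$ for all $M$ and all $P\geq0$, with constants $0<a\le A$;
\item[(H2)] $F(M)=\tr M$ whenever $M$ has rank at most one.
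\end{itemize}
A Lipschitz function $F$ satisfies (H1) as soon as its gradient satisfies $DF\geq aI$ almost everywhere. By (H2), the function $\tanh(x\cdot\nu/\sqrt2)$ solves (\ref{eq}) for every unit vector $\nu$. The following is therefore a special case of \cite[Theorem 1.1]{DSS}. It is not used in the proofs.

\begin{theo}\label{DS}
Let $N=2$ and assume (H1), (H2). The level sets of a viscosity solution of (\ref{eq}) with $|u|\le1$ and $\partial_2u>0$ are straight lines.
\end{theo}

We use freely the Schauder estimates and the strong maximum principle for linear equations. In Section \ref{sec6} we also need some standard facts on viscosity solutions, see \cite{CC,CIL}. Here $\mathcal M^-$ is Pucci's minimal operator with constants $a,A$.

\begin{prop}\label{visc}
Assume (H1), and let $k,\tilde k$ be bounded and uniformly continuous on $\R^N$.
\begin{enumerate}
\item The equation $F(D^2v)-v=k$ has a bounded solution in $\R^N$, and bounded subsolutions lie below bounded supersolutions.
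\item Bounded solutions of $F(D^2v)=k$ satisfy interior $C^{1,\beta}$ estimates.
\item If $F(D^2v)=k$ and $F(D^2\tilde v)=\tilde k$, then $\mathcal M^-(D^2(v-\tilde v))\le k-\tilde k$.
\item If $v\geq0$ and $\mathcal M^-(D^2v)\le v$ in $\R^N$, then $v>0$ or $v\equiv0$.
\end{enumerate}
\end{prop}

Replacing $u$ by $u(\sqrt2\,\cdot)$ and $F$ by $2F(\cdot/2)$ preserves (H1), (H2) and homogeneity, and doubles the nonlinearity. So from now on we work with
$$f(u)=\tfrac12(u-u^3),\qquad g(z)=\tanh(z/2).$$
We shall often use the identities
$$g'=\frac{1-g^2}2,\qquad g''=-gg'=-f(g),\qquad f'(g)=3g'-1,\qquad e^{-z}=\frac{1-g}{1+g}.$$
A function is called even if $v(-x)=v(x)$.

\section{Comparison principles}

In this section $\Phi$ is a positive function on $\R^d$ with $|D^j\Phi|\le C_j\Phi$ for all $j$. Let $\cX_j$ be the space of functions with finite norm $\|v\|_j=\|v/\Phi\|_{C^{j,1/2}(\R^d)}$. All linear operators are of second order, in nondivergence form and uniformly elliptic, with coefficients bounded in $C^{0,1/2}(\R^d)$.

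\begin{defi}
The operator $L$ is coercive if there is $W\in\cX_2$ such that $\inf W/\Phi>0$ and $LW\le-\Phi$.
\end{defi}
This property is preserved by uniformly small changes of the coefficients.

\begin{prop}\label{MP}
Let $D$ be open, and let $W\in\cX_2$ satisfy $\inf W/\Phi>0$ and $LW\le-\Phi$ in $D$. If $v\le C\Phi$ and $Lv\geq0$ in $D$, and $v\le0$ on $\partial D$, then $v\le0$ in $D$.

If $L$ is coercive with coefficients in $C^{j,1/2}$, it is an isomorphism from $\cX_{j+2}$ onto $\cX_j$, and $|v|\le W\sup|Lv/\Phi|$ for $v\in\cX_2$.
\end{prop}
\proof The function $v/W$ is bounded above. It is a subsolution for an operator with bounded coefficients whose zero order coefficient is $LW/W\le-c<0$. At a positive maximum of $v/W-\iota\sqrt{1+|x|^2}$ we get $v/W\le C\iota$. Letting $\iota\to0$ gives the first statement. With $D=\R^d$ it gives the bound on $|v|$. To solve $Lv=k$, solve the Dirichlet problem on large balls and use this bound and the Schauder estimates. \qed

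\begin{prop}\label{crit}
Suppose that $L_0\Phi\le-c\Phi$ and $L_1\Phi\le-c\Phi$ outside a closed ball $K$, with $c>0$, and that $L_0$ is coercive while $L_1$ is not. Let $L_\lambda=(1-\lambda)L_0+\lambda L_1$.
\begin{enumerate}
\item There are $\lambda_*\in(0,1]$ and a positive $\phi\in\cX_2$ with $L_{\lambda_*}\phi=0$. If $\Phi$ is even and the operators commute with $x\mapsto-x$, then $\phi$ can be taken even.
\item $L_{\lambda_*}-\kappa$ is coercive for every $\kappa\in C_c^\infty$ with $\kappa\geq0$, $\kappa\not\equiv0$.
\end{enumerate}
\end{prop}
\proof 1. Let $\lambda_*$ be the least $\lambda$ for which $L_\lambda$ is not coercive. For $\lambda<\lambda_*$ let $W_\lambda=-L_\lambda^{-1}\Phi$ and $m_\lambda=\sup W_\lambda/\Phi$. Since $|L_\lambda\Phi|\le C\Phi$, Proposition \ref{MP} gives $\Phi\le CW_\lambda$. If $m_\lambda$ were bounded along a sequence $\lambda\to\lambda_*$, a limit of the $W_\lambda$ would show that $L_{\lambda_*}$ is coercive. Hence $m_\lambda\to\infty$. Proposition \ref{MP} in $\R^d\setminus K$ gives
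$$m_\lambda\le\max\big(1/c,\ \max_KW_\lambda/\Phi\big),$$
so $m_\lambda$ is eventually attained in $K$. A subsequence of $W_\lambda/m_\lambda$ thus converges to a solution $\phi\geq0$, $\phi\not\equiv0$, which is positive by the strong maximum principle. In the symmetric case $W_\lambda$ is even by uniqueness.

2. Write $L=L_{\lambda_*}$. For a large constant $k$, the operator $L-\kappa-k$ is coercive. If $L-\kappa$ were not, part 1 would give $k'\geq0$ and a positive $\psi\in\cX_2$ with $L\psi=(\kappa+k')\psi\geq0$. Let $m=\max_K\psi/\phi$. By Proposition \ref{MP} in $\R^d\setminus K$ we have $\psi\le m\phi$ everywhere, with equality somewhere. Hence $\psi=m\phi$ and $\kappa\psi\equiv0$, a contradiction. \qed

\section{A stable solution in the plane}

We write $X=(x,y)\in\R^2$. There are two parameters. First $z_0$ is fixed large, and we put $\eta=1-g(z_0)$. Then $\eps>0$ is taken small. Constants may depend on $z_0$, but they do not depend on $\eps$ unless this is indicated. The constants in $O(\eta)$ are absolute, once $\eps$ is small. The notation $v=\cO(\omega)$ means that $|D^jv|\le C_j\omega$ for all $j\geq0$.

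Linear changes of variables preserve the rank of a Hessian, so we may use in place of the Laplacian the operator
$$\Delta_\eps=A_0:D^2,\qquad A_0=\diag(\eps,1-\eps).$$

\medskip\noindent{\bf The function $U$.} Let $\mu>0$ be given by $(1-\eps)\mu^2=\eps/3$, and set
$$z=\log\frac{\mu\cosh y}{\cosh x},\qquad s=\tanh x,\qquad p=\frac1{\cosh x},\qquad q=\frac1{\cosh y}=\mu pe^{-z}.$$
The variable $z$ is borrowed from the explicit four-ended solutions of the elliptic sine-Gordon equation. All its derivatives are bounded independently of $\eps$. Functions of one variable, such as $g$, are evaluated at $z$ unless stated otherwise. For such a function $k$,
\begin{align}
\Delta_\eps k&=k''-\eps p^2(k'+k'')+\tfrac\eps3p^2e^{-2z}(k'-k''),\label{d1}\\
\Delta_\eps(p^2k)&=p^2\big[\Delta_\eps k+\eps(4-6p^2)k+4\eps s^2k'\big].\label{d2}
\end{align}
In particular $\Delta_\eps g+f(g)=-\frac\eps3p^2(1-g)^2(1+2g)$. The function $w=\frac13(1-g)^2$ satisfies
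$$w''+f'(g)w=\tfrac13(1-g)^2(1+2g),\qquad e^{-2z}(w'-w'')=-\tfrac12(1-g)^4 .$$
Therefore $U_0=g+\eps p^2w$ satisfies
\begin{equation}\label{res}
\Delta_\eps U_0+f(U_0)=\cO\big(\eps^2p^2(1-g)^2\big).
\end{equation}

Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,z_0]$ and $\chi=1$ on $[z_0+1,\infty)$. To a positive function $\varphi$ on $\R$ we associate
$$\gamma=-\Big(\log\frac{\varphi}{g'}\Big)',\qquad J=\frac{\varphi''}\varphi+f'(g)=\gamma^2+2g\gamma-\gamma' .$$

\begin{lemm}\label{profile}
There is a smooth $\varphi>0$, with $|\varphi^{(j)}|\le C_j\varphi$ for all $j$, such that:
\begin{enumerate}
\item $J\le-c<0$ on $(-\infty,z_0+1]$, and $(\varphi,\varphi',\varphi'')\to(1,0,0)$ at $-\infty$;
\item on $[z_0,\infty)$ we have $\gamma_0\le\gamma\le\frac14$ and $0\le\gamma'\le1$, where $\gamma_0=\frac14e^{-9/2}$. In particular $J\le\frac94\gamma\le\frac9{16}$ there.
\end{enumerate}
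\end{lemm}
\proof Let $k=(1+g)/g'^2$. For $z\le z_0+2$ let
$$S(z)=4k(z_0+2)+\int_z^{z_0+2}k,\qquad\varphi=g'S .$$
Then $\varphi''+f'(g)\varphi=(g'^2S')'/g'=-1$. At $-\infty$ we have $g'\sim2e^z$ and $S\sim e^{-z}/2$. So $\varphi\to1$, then $\varphi''\to0$ by the equation, and hence $\varphi'\to0$. This gives 1.

Next, $\gamma=k/S$ satisfies $\gamma(z_0+2)=\frac14$ and $\gamma'=\frac{1+3g}2\gamma+\gamma^2$. Thus $0\le\gamma'\le\frac94\gamma$ and $\gamma_0\le\gamma\le\frac14$ on $[z_0,z_0+2]$. For $z\geq z_0+1$ we redefine $\gamma$, and with it $\varphi$, by replacing $\gamma'$ with $(1-\chi(z-1))\gamma'$. Then $\gamma$ is constant after $z_0+2$, and 2 holds. \qed

From now on the weight of Section 3 is
$$\Phi=p^2\varphi(z).$$
We have $c(1-g)^2\le\varphi\le C(1-g)$. The coefficient $\frac\eps3p^2e^{-2z}=(1-\eps)q^2$ in (\ref{d1}) is at most $\min(1,\eps e^{-2z})$, and $(\varphi'-\varphi'')/\varphi$ is bounded and tends to $0$ at $-\infty$. So (\ref{d1}) and (\ref{d2}) give
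\begin{equation}\label{JPhi}
\big(\Delta_\eps+f'(g)\big)\Phi=(J+o(1))\Phi\quad\mbox{uniformly in $\R^2$, as }\eps\to0 .
\end{equation}

\begin{lemm}\label{U}
There is an even function $U=U_0+V$, with $V=\cO(\eps^2\Phi)$, such that
$$\Delta_\eps U+f(U)=\chi(z)V .$$
\end{lemm}
\proof By Lemma \ref{profile}, $J-\chi\le-c$ on $\R$. By (\ref{res}) and (\ref{JPhi}), for $C$ large and $\eps$ small, $\pm C\eps^2\Phi$ are a supersolution and a subsolution of the equation for $V$. Monotone iteration gives an even solution between them. By the Schauder estimates it belongs to every $\cX_j$.

To get bounds independent of $\eps$ we argue by induction. If the derivatives of $V$ of order less than $j$ are $O(\eps^2\Phi)$, a derivative $\partial^jV$ of order $j$ satisfies
$$\big(\Delta_\eps+f'(U)-\chi\big)\partial^jV=O(\eps^2\Phi).$$
This operator is coercive with $W=C\Phi$, so $|\partial^jV|\le C_j\eps^2\Phi$ by Proposition \ref{MP}. \qed

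For $z\le0$ we have $g'\geq e^z/2\geq\mu p/2$, and for $z\geq0$ we have $g'\geq c\varphi$. Hence
\begin{equation}\label{range}
|U-g|\le C\eps\Phi,\qquad 1-|g|\geq g'\geq c\sqrt\eps\,\Phi .
\end{equation}
In particular $|U|<1$.

\medskip\noindent{\bf The Hessian of $U$.} On $S_2$ we use the linear coordinates
$$m_\pm=-M_{22}\pm M_{12},\qquad m_0=M_{11}-M_{22}.$$
On the open cone $\cC=\{m_+>0,\ m_->0\}$ we put
$$\rho=\frac{2m_+m_-}{m_++m_-},\qquad
\xi=\Big(\frac12\log\frac{m_+}{m_-},\ -\log\frac{m_++m_-}2,\ \frac{m_0}\rho\Big).$$
The map $\xi$ is a diffeomorphism from $\cC$ onto $\R^3$. Since $\rho/m_\pm=1\mp\tanh\xi_1$, differentiation shows that
\begin{equation}\label{poly}
\mbox{the entries of $D\rho$ and $\rho D\xi_i$ are polynomials in $\tanh\xi_1$ and $\xi_3$.}
\end{equation}
We also have $\min m_\pm\le\rho\le2\min m_\pm$ and $\det M=-M_{22}(\rho-m_0)$. Therefore the closed cone
$$\cK=\{|m_0|\le6\eta\min(m_+,m_-)\}$$
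contains $\cC\cap\{|\xi_3|\le3\eta\}$, and $\cK\cap\cC$ contains no singular matrix.

\begin{lemm}\label{hess}
In $\Omega=\{y>0,\ z>z_0-3\}$ we have $D^2U\in\cC$ and
\begin{gather*}
m_\pm(D^2U)=gg'(1\pm s)(1+\cO(\eps)),\qquad\rho(D^2U)=gg'p^2(1+\cO(\eps)),\\
\xi(D^2U)=\Big(x,\ -\log(gg'),\ -\frac{1-g}g\Big)+\cO(\eps).
\end{gather*}
Where $z\le z_0-3$, the distance from $D^2U$ to $\cK$ is at least $c_\eps\Phi$, with $c_\eps>0$.
\end{lemm}
\proof For $z\geq-1$ and $y>0$ we have $U=g+\cO(\eps p^2g')$ and $z_y=\sqrt{1-q^2}=1+\cO(\eps p^2)$. Also $z_x=-s$ and $z_{xx}=-p^2$. Hence
\begin{equation}\label{mm}
m_\pm=gg'(1\pm s)+\cO(\eps p^2g'),\qquad m_0=-(1-g)p^2g'+\cO(\eps p^2g').
\end{equation}
Since $p^2=(1-s)(1+s)$, the formulas in $\Omega$ follow.

Let $-1\le z\le z_0-3$. By evenness we may assume $y>0$. Here $1-g\geq10\eta$, and $1-|s|\le p^2$. So (\ref{mm}) gives
$$|m_0|-6\eta\min m_\pm\geq3\eta\,p^2g'\geq c\Phi .$$
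If $z\le-1$, then
$$U_{yy}=g'\big(|g|(1-q^2)+q^2\big)+O(\eps p^2)\geq c\mu p-C\eps p^2\geq c\sqrt\eps\,\Phi,$$
whereas $M_{22}\le0$ on $\cK$. \qed

In the variables $(x,z)$ the set $\Omega$ is a half-plane, and the differential of $(\xi_1,\xi_2)\circ D^2U$ is $I+O(\eta)$. This map is therefore a bi-Lipschitz diffeomorphism onto an open set $\Omega'\subset\R^2$, and it sends $\Omega\cap\{z\geq z_0\}$ to a closed subset of $\R^2$. Its inverse $X(\xi_1,\xi_2)$ has derivatives of all orders bounded independently of $\eps$. In $\Omega$ we set
$$\Sigma=\xi_3(D^2U),\qquad \tilde V=\frac{\chi(z)V}{\rho(D^2U)}=\cO(\eps^2).$$
For $z\geq z_0$ we have $|\Sigma|\le2\eta$ and $\nabla\Sigma=O(\eta)$.

\medskip\noindent{\bf The operator.} Fix $\theta_1\in C_c^\infty(-\eta,\eta)$ equal to $1$ near $0$. Fix also $\theta_2\in C_c^\infty(-\eps^2,\eps^2)$ such that
$$\theta_2(\sigma)=\sigma\ \mbox{ near }0,\qquad-\eps^2\le\theta_2'\le1 .$$
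Note that $|\theta_2|\le\eps^2$. By a {\em cutoff} we mean an even $\vartheta\in C_c^\infty(\R^2)$ with $0\le\vartheta\le1$ and $|\nabla\vartheta|\le1$. Given a cutoff, let $\tau=\frac34\chi(z)(1-\vartheta)$. For $\xi\in\Omega'\times\R$ define
$$E(\xi)=-\tilde V(X)\theta_1(\sigma)+\tau(X)\theta_2(\sigma),\qquad X=X(\xi_1,\xi_2),\quad\sigma=\xi_3-\Sigma(X).$$
Extended by zero, $E$ is smooth on $\R^3$ with bounded derivatives, and $|\xi_3|\le3\eta$ on its support. Finally let
$$G_\vartheta(M)=\begin{cases}A_0:M+\rho(M)E(\xi(M))&\mbox{if }M\in\cC,\\ A_0:M&\mbox{otherwise.}\end{cases}$$

\begin{prop}\label{G}
For $\eps$ small and any cutoff $\vartheta$, the function $G=G_\vartheta$ has the following properties.
\begin{enumerate}
\item $G$ is Lipschitz, $DG\geq\frac\eps2I$ a.e., and $G(M)=A_0:M$ if $\det M=0$.
\item $G(D^2U)+f(U)=0$ in $\R^2$.
\item For some $c_\eps>0$, the map $(X,P)\mapsto DG(D^2U(X)+\Phi(X)P)$ is smooth, with bounded derivatives of all orders, on $\R^2\times\{|P|\le c_\eps\}$.
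\item $DG(D^2U)=A_0+b+\tau n$. The matrix fields $b$, defined on $\R^2$, and $n$, defined on $\{z\geq z_0\}$, are even and independent of $\vartheta$, and
$$b=\cO(\eps^2),\qquad n=\diag(1,-1)+O(\eta),\qquad n:D^2U_x=n:D^2U_y=0 .$$
\end{enumerate}
\end{prop}
\proof 1. The term $\rho E$ vanishes outside $\cK\cap\cC$, hence on singular matrices. It tends to zero at $\partial\cC$. On its support, (\ref{poly}) gives
\begin{gather*}
D(\rho E)=\tau\theta_2'(\sigma)\,\rho D\sigma+O(\eps^2),\\
\rho D\sigma=Dm_0-\xi_3D\rho-\rho D(\Sigma\circ X)=\diag(1,-1)+O(\eta).
\end{gather*}
So $G$ is Lipschitz. The number $\theta=\tau\theta_2'$ lies in $[-\eps^2,\frac34]$. If it is negative, then $DG=A_0+O(\eps^2)$. Otherwise
$$A_0+\theta\rho D\sigma-\eps I=\diag(\theta,1-2\eps-\theta)+O(\theta\eta)\geq\theta\big(\tfrac14-O(\eta)\big)I\geq0 .$$
In both cases $DG\geq\frac\eps2I$.

2. At $M=D^2U(X)$ with $X\in\Omega$ we have $\sigma=0$, so $\rho E=-\chi(z)V$. The same holds in $-\Omega$ by evenness. At the remaining points $\chi(z)=0$ and $D^2U\notin\cK$. We conclude by Lemma \ref{U}.

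3. Outside $\pm\Omega$ the map equals $A_0$, by Lemma \ref{hess}. In $\Omega$, the same lemma shows that the functions $\log m_\pm(D^2U)$ have bounded derivatives, and that $\Phi/m_\pm(D^2U)$ and $\Sigma$ are $\cO(1)$. Hence $\xi(D^2U+\Phi P)$ is defined for $|P|$ small and has bounded derivatives in $(X,P)$. By (\ref{poly}), $DG$ is a function of $\xi$ with bounded derivatives.

4. In $\Omega$ take $b=-D(\rho\,\tilde V\circ X)$ and $n=\rho D\sigma$, evaluated at $D^2U$. Extend them evenly, and extend $b$ by zero. The last identities follow by differentiating $\sigma(D^2U)=0$. \qed

\noindent{\bf The linearized equation.} The linearization of $G_\vartheta+f$ at $U$ is
$$L_\vartheta=\big(A_0+b+\tfrac34\chi(z)(1-\vartheta)n\big):D^2+f'(U).$$

\begin{lemm}\label{coer}
If $z_0$ is large and $\eps$ is small, then $L_0\Phi\le-c\Phi$ in $\R^2$.
\end{lemm}
\proof For $z\le z_0$ this follows from (\ref{JPhi}) and Lemma \ref{profile}. For $z\geq z_0$, the ratio $|D^2\Phi|/\Phi$ is bounded by an absolute constant, and
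$$\frac{\varphi'}\varphi=-1-\gamma+O(\eta),\qquad\frac{\varphi''}\varphi=1+J+O(\eta).$$
Therefore
\begin{align*}
\frac{\Phi_{xx}-\Phi_{yy}}\Phi&=4s^2\Big(1+\frac{\varphi'}\varphi\Big)-p^2\Big(2+\frac{\varphi'}\varphi+\frac{\varphi''}\varphi\Big)+O(\eps)\\
&=-4\gamma s^2-(2-\gamma+J)p^2+O(\eta)\ \le\ -4\gamma-Jp^2+O(\eta).
\end{align*}
Since $\gamma\geq\gamma_0$, an absolute constant, we can fix $z_0$ so large that $n:D^2\Phi\le(-\frac72\gamma-Jp^2)\Phi$. With $\tau=\frac34\chi$ we obtain
$$\frac{L_0\Phi}\Phi\le(1-\tau p^2)J-\tfrac72\tau\gamma+o(1).$$
For $z\le z_0+1$ this is at most $J/4+o(1)\le-c$. For $z\geq z_0+1$ it is at most $(\frac94-\frac{21}8)\gamma+o(1)\le-c$. \qed

\begin{lemm}\label{unst}
If $\eps$ is small, there is a cutoff $\vartheta_1$ such that $L_{\vartheta_1}$ is not coercive.
\end{lemm}
\proof Let $Q(\zeta)=\int A_0\nabla\zeta\cdot\nabla\zeta-f'(U)\zeta^2$. Suppose that $\zeta\in C_c^\infty$, that $\vartheta=1$ on its support, and that $L_\vartheta W\le0$ for some $W>0$. Put $A_1=A_0+b$. Multiply the inequality by $\zeta^2/W$, integrate by parts and complete the square in $\nabla\log W$. This gives
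$$\int f'(U)\zeta^2\le\int A_1^{-1}Y\cdot Y,\qquad Y=A_1\nabla\zeta+\tfrac12\zeta\dv b .$$
Since $b=\cO(\eps^2)$ and $A_1\geq\frac\eps2I$, it follows that
\begin{equation}\label{Q}
Q(\zeta)\geq-C\eps^2\|\zeta\|^2_{H^1},
\end{equation}
with $C$ independent of $\zeta$ and $\vartheta$. By density, it is enough to violate (\ref{Q}) with some $\zeta\in H^1(\R^2)$.

Fix $\beta\in C_c^\infty(\R)$ with $\int(\beta'^2-2p^2\beta^2)\,dx<0$, and take $\zeta=\beta(x)g'(z)$. By (\ref{d1}) and the expansion $f'(U)=f'(g)-\eps p^2g(1-g)^2+O(\eps^2)$,
$$\big(\Delta_\eps+f'(U)\big)g'=\eps p^2T(g)+O(\eps^2),\qquad T(g)=\tfrac16(1-g)^2(2+g)(1+3g^2).$$
We have $\int g'^2dz=\frac23$ and $\int T(g)g'dz=\int_{-1}^1T=\frac43$. Moreover
$$z=|y|-\log(2\cosh x/\mu)+\log(1+e^{-2|y|}),$$
so by dominated convergence $\int k(z)\,dy\to2\int k\,dz$ as $\eps\to0$, for every continuous $k$ with $|k|\le Cg'$. Hence $\|\zeta\|_{H^1}\le C$ and
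$$Q(\zeta)=\int\eps\beta'^2g'^2-\beta^2g'\big(\Delta_\eps+f'(U)\big)g'=\tfrac43\eps\int(\beta'^2-2p^2\beta^2)\,dx+o(\eps).$$
This violates (\ref{Q}) for $\eps$ small. \qed

\noindent{\em Proof of Proposition \ref{stable}.} Fix $z_0$ and $\eps$ so that all the above holds. Proposition \ref{crit} applies to $L_0$ and $L_{\vartheta_1}$. It gives a cutoff $\vartheta=\lambda_*\vartheta_1$ and an even $\phi>0$ with $L_\vartheta\phi=0$. By the Schauder estimates $\phi$ belongs to every $\cX_j$. The function $U$ takes values in $(-1,1)$, tends to $1$ at both ends of the $y$ axis, and tends to $-1$ at both ends of the $x$ axis. So it is not one-dimensional. By Proposition \ref{G}, the change of variables $x=\sqrt\eps\,x_1$, $y=\sqrt{1-\eps}\,x_2$ turns $G_\vartheta$ into an operator satisfying (H1) and (H2). \qed

\section{Proof of the failure of one-dimensionality}

We can now state and prove the main result. By Theorem \ref{DS}, the range of dimensions is optimal.

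\begin{theo}\label{th1}
Let $N\geq3$. There are an operator $F$ satisfying (H1), (H2) and a function $u\in C^\infty(\R^N)$ such that
$$F(D^2u)+u-u^3=0,\qquad|u|<1,\qquad\partial_Nu>0\qquad\mbox{in }\R^N,$$
and no level set of $u$ is a hyperplane.
\end{theo}

\noindent{\em Proof of Theorem \ref{th1}.} We keep $U$, $\phi$, $G=G_\vartheta$ and $L=L_\vartheta$ from the proof of Proposition \ref{stable}. Constants may now depend on $\eps$. We work in $\R^3$, with variables $(X,t)$ and weight $\Phi(X)$. We first solve the equation up to a small error supported in two cylinders, and then absorb the error into the operator.

As $L_0$ is injective, the function $L_0\phi=\frac34\chi\vartheta\,n:D^2\phi$ is not identically zero. So $n:D^2\phi\neq0$ at some point $X_0$ with $y>0$ and $z>z_0$. The matrices $D^2U_x$ and $D^2U_y$ are independent there, because $(\xi_1,\xi_2)\circ D^2U$ is a diffeomorphism, and they are orthogonal to $n$. Hence
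\begin{equation}\label{indep}
D^2U_x(X_0),\ D^2U_y(X_0),\ D^2\phi(X_0)\ \mbox{ form a basis of }S_2 .
\end{equation}
Let $B$ and $B'$ be the balls of center $X_0$ and radii $r$ and $2r$. We take $r$ so small that $\overline{B'}\subset\{y>0,\ z>z_0\}$, and that on $B'$ these three matrices stay close to their values at $X_0$. Fix an even $\kappa\in C_c^\infty(B\cup-B)$ with $\kappa\geq0$, $\kappa\not\equiv0$. By Proposition \ref{crit}, $L-\kappa$ is coercive in $\R^2$. With the same $W$,
$$\cL=L+\partial_{tt}-\kappa$$
is coercive in $\R^3$. Let $\alpha(t)=\delta\tanh(\delta t)$, with $\delta>0$ small.

\medskip\noindent{\bf Claim 1:} There is a smooth $v$, even in $X$, with $\|v\|_3\le C\delta^2$, such that $u=U+\alpha(t)\phi+v$ solves
\begin{equation}\label{pen}
G(D_X^2u)+u_{tt}+f(u)=\kappa v .
\end{equation}

Let $\mathcal N(\psi)=G(D^2U+D_X^2\psi)+f(U+\psi)-L\psi$. By parts 2 and 3 of Proposition \ref{G}, we have $\mathcal N(0)=0$ and, for $\psi_1,\psi_2$ small in $\cX_3$,
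$$\|\mathcal N(\psi_1)-\mathcal N(\psi_2)\|_1\le C(\|\psi_1\|_3+\|\psi_2\|_3)\|\psi_1-\psi_2\|_3 .$$
Equation (\ref{pen}) reads $v=-\cL^{-1}\big(\alpha''\phi+\mathcal N(\alpha\phi+v)\big)$. Since $\|\alpha\phi\|_3\le C\delta$ and $\|\alpha''\phi\|_1\le C\delta^3$, the right side is a contraction of a ball of radius $C\delta^2$ in $\cX_3$. It preserves evenness in $X$. The fixed point is smooth because $G$ is smooth near the values of $D_X^2u$.

\medskip\noindent{\bf Claim 2:} We have $u_t>0$, and $u_t=\alpha'(t)\tilde\phi$ with $\|\tilde\phi-\phi\|_2\le C\delta$.

Differentiating (\ref{pen}) gives
$$\hat\cL u_t=-\alpha'\kappa\phi,\qquad\hat\cL=DG(D_X^2u):D_X^2+\partial_{tt}+f'(u)-\kappa .$$
The coefficients of $\hat\cL-\cL$ are $O(\delta)$ in $C^{0,1/2}$, so $\hat\cL$ is coercive. As $u_t\in\cX_2$, Proposition \ref{MP} gives $u_t\geq0$, and the strong maximum principle gives $u_t>0$.

The operator
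$$\cL'\psi=\frac1{\alpha'}\hat\cL(\alpha'\psi)=\hat\cL\psi+2\frac{\alpha''}{\alpha'}\psi_t+\frac{\alpha'''}{\alpha'}\psi$$
also differs from $\cL$ by $O(\delta)$. Since $\cL\phi=-\kappa\phi$, the solution of $\cL'\tilde\phi=-\kappa\phi$ satisfies $\|\tilde\phi-\phi\|_2\le C\delta$. Then $u_t=\alpha'\tilde\phi$, because $\hat\cL$ is injective.

\medskip\noindent{\bf Claim 3:} There is a function $G_1$ on $S_2$, with Lipschitz constant at most $C\delta$, such that $G_1(M)=0$ if $\det M=0$, and $G_1(D_X^2u)=-\kappa v$ in $\R^3$.

A real Lipschitz function on any subset of $S_2$ extends to $S_2$ with the same constant. So it suffices to check that two prescribed values differ by at most $C\delta$ times the distance between the corresponding matrices. This also shows that the prescription is consistent. We may assume that one of the values is not zero. By evenness, the first matrix is then $D_X^2u(X,t)$ with $X\in B$.

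Suppose that the second matrix is $D_X^2u(X',t')$ with $X'\in\pm B'$, say $X'\in B'$. Use $\alpha\in(-\delta,\delta)$ as a variable in place of $t$. By Claims 1 and 2, the partial derivatives of the map $(x,y,\alpha)\mapsto D_X^2u$ are
$$D^2U_x+O(\delta),\qquad D^2U_y+O(\delta),\qquad D^2\phi+O(\delta).$$
By (\ref{indep}) and the choice of $r$, this map is bi-Lipschitz on the convex set $B'\times(-\delta,\delta)$, with constants independent of $\delta$. On the other hand $\nabla_X(\kappa v)=O(\delta^2)$ and $\partial_\alpha(\kappa v)=\kappa(\tilde\phi-\phi)=O(\delta)$. This gives the required inequality.

In the remaining cases the second value is zero and the first is $O(\delta^2)$. It is then enough to show that the distance between the matrices is bounded below independently of $\delta$. The compact set $D^2U(\overline B)$ lies in the interior of $\cK$. So it is at positive distance from the singular matrices and, by Lemma \ref{hess}, from the matrices $D^2U(X')$ with $X'\notin\pm\Omega$. It is also at positive distance from $D^2U(\Omega\setminus B')$, because $(\xi_1,\xi_2)\circ D^2U$ is bi-Lipschitz. Since $D_X^2u=D^2U+O(\delta)$ uniformly, Claim 3 follows.

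\medskip
For $\delta$ small we have $D(G+G_1)\geq\frac\eps4I$, and $(G+G_1)(M)=A_0:M$ on singular matrices. By (\ref{pen}),
$$(G+G_1)(D_X^2u)+u_{tt}+f(u)=0 .$$
Put $x=\sqrt\eps\,x_1$, $y=\sqrt{1-\eps}\,x_2$ and $t=x_N$. For $M\in S_N$ with upper left $2\times2$ block $M'$, define
$$F(M)=(G+G_1)\big(A_0^{-1/2}M'A_0^{-1/2}\big)+\sum_{i\geq3}M_{ii}.$$
Then $F$ satisfies (H1). It satisfies (H2) because $M'$ is singular when $M$ has rank at most one. We have $F(D^2u)+f(u)=0$ and $\partial_Nu>0$.

Since $|u-U|\le C\delta\Phi$, (\ref{range}) gives $|u|<1$ for $\delta$ small. Finally $u(0,y,0)\to1$ as $y\to\infty$, while $u(x,y,0)\to-1$ as $x\to\pm\infty$ for each $y$. So every level set meets some line parallel to the $x$ axis in at least two points without containing it, and is not a hyperplane. \qed

\section{Existence of non planar solutions with limits $\pm1$}\label{sec6}

The solution of Theorem \ref{th1} does not satisfy (\ref{lim}). An independent construction gives the following.

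\begin{theo}\label{th2}
Let $N\geq5$. There is an operator $F$ satisfying (H1), (H2) and $F(tM)=tF(M)$ for $t>0$, for which (\ref{eq}) has a viscosity solution $u\in C^{1,\beta}(\R^N)$ with $|u|<1$, $\partial_Nu>0$ and (\ref{lim}), which is not one-dimensional. Its level sets are Lipschitz graphs.
\end{theo}

By adding variables as above, it suffices to treat $N=5$. We write points as $(X,y)$, with $X=(X_1,X_2)\in\R^2\times\R^2$, and we put $r=|X|$, $\langle r\rangle=\sqrt{1+r^2}$. The function $(|X_1|^2-|X_2|^2)/r$ is the classical one-homogeneous solution of a uniformly elliptic equation in $\R^4$, see \cite{HNY}. We need a smooth version of it whose gradient is injective. Let
$$h(X)=\psi(r)\frac{|X_1|^2-|X_2|^2}{r^2},\qquad\psi''=\langle r\rangle^{-3/2},\quad\psi(0)=\psi'(0)=0 .$$
It is smooth, and $|D^jh|\le C_j\langle r\rangle^{1-j}$.

\begin{lemm}\label{h}
The map $\nabla h$ is injective and $|(D^2h)^{-1}|\le C\langle r\rangle^2$. The matrix $D^2h$ has one eigenvalue above $c/\langle r\rangle$ and one below $-c/\langle r\rangle$.
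\end{lemm}
\proof Write $(|X_1|,|X_2|)=(r_1,r_2)=(r\cos\theta,r\sin\theta)$. Then $h=\bar h(r_1,r_2)$, where $\bar h=\psi(r)\cos2\theta$ is smooth on $\R^2$. Since $\psi''$ is positive and decreasing for $r>0$,
$$\frac{\psi'}2\le\frac\psi r<\psi',\qquad\frac{\psi'}r\geq\psi'',\qquad\Big(\frac\psi r\Big)'\geq\frac{\psi''}2 .$$
Therefore
$$\det D^2\bar h=\psi''\Big(\frac{\psi'}r-\frac{4\psi}{r^2}\Big)\cos^22\theta-4\Big[\Big(\frac\psi r\Big)'\Big]^2\sin^22\theta\le-\langle r\rangle^{-3}.$$
With $\beta_\pm=\psi/r\pm\psi'/2$ we have $0\le3\beta_-<\beta_+$, and
$$\bar h_1+i\bar h_2=\beta_+e^{-i\theta}-\beta_-e^{3i\theta},\qquad\frac{\bar h_1}{r_1}=\frac{\psi'+4\beta_-\sin^2\theta}r\geq\frac c{\langle r\rangle}.$$
By symmetry $\bar h_2/r_2\le-c/\langle r\rangle$. The eigenvalues of $D^2h$ are these two quotients and those of $D^2\bar h$, so the bounds follow.

Since $3\beta_-<\beta_+$, the map $\nabla\bar h$ is injective on every circle centered at the origin. Its Jacobian is negative, so by degree theory it is injective on every disc. Finally $\nabla h=(\frac{\bar h_1}{r_1}X_1,\frac{\bar h_2}{r_2}X_2)$, and the two quotients have fixed signs. Hence $\nabla h$ determines $\nabla\bar h$, then $(r_1,r_2)$, and then $X$. \qed

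\noindent{\em Proof of Theorem \ref{th2}.} For $R$ large, let $\Gamma$ be the graph of $Rh(X/R)$. Let $\nu$ be its upward normal, $\kappa_i$ its principal curvatures and $\cH=\sum\kappa_i$. Put
$$\omega=(R^2+|X|^2)^{-1/2},\qquad\Lambda=\log(1/\omega).$$
Constants are independent of $R$. We have $|\nabla^j\cH|\le C_j\omega^{1+j}$. By Lemma \ref{h}, the map $X\mapsto\nu$ is a diffeomorphism onto an open set whose closure lies in the open upper hemisphere, and the differential of its inverse is bounded by $C/(R\omega^2)$. Define $H$ on the unit sphere by
$$H(\pm\nu(X))=\tfrac83\cH(X),\qquad H=0\ \mbox{ elsewhere.}$$
It is continuous, because $\cH\to0$ at infinity. Its supremum and its Lipschitz constant are at most $C/R$.

\medskip\noindent{\bf The operator.} Let $K\geq2$ be a large constant, and let $\|\cdot\|$ be the operator norm. Let $\mathcal D$ be the open cone of the matrices
$$M=\lambda\,e\otimes e+B,\qquad|e|=1,\quad Be=0,\quad|\lambda|>K\|B\| .$$
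Here $\lambda$, $B$ and $\pm e$ are determined by $M$. Let $E=0$ outside $\mathcal D$. In $\mathcal D$ let $E(M)$ be the median of the three numbers
$$K\lambda_{\min}(B)\le0,\qquad\big(|\lambda|-K\|B\|\big)H(e),\qquad K\lambda_{\max}(B)\geq0 .$$
Then $E$ is continuous, positively homogeneous, and zero on matrices of rank at most one. Locally in $\mathcal D$, the first and third numbers are $K\min(\lambda_i(M),0)$ and $K\max(\lambda_j(M),0)$ for two of the ordered eigenvalues of $M$. So they are Lipschitz and nondecreasing in $M$. The gradient of the second is $O(K/R)$. Hence $F=\tr+E$ satisfies (H1) and (H2) for $R$ large, with ellipticity constants independent of $R$.

Let $d$ be the signed distance to $\Gamma$, positive above it. For $R$ large it is smooth in the set $\{|d|\le5\Lambda\}$. There we evaluate $\nu$, $\kappa_i$ and $\cH$ at the nearest point of $\Gamma$. We have $\nabla d=\nu$ and $D^2d\,\nu=0$. The extreme eigenvalues of $D^2d$ have opposite signs and moduli between $c\omega$ and $C\omega$, and
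$$\Delta d=-\cH-d\,\mathcal A,\qquad c\omega^2\le\mathcal A=\sum\frac{\kappa_i^2}{1-d\kappa_i}\le C\omega^2 .$$
Consider $M=t\,\nu\otimes\nu+t'D^2d$ with $|t|\le2t'\le2$. If $K$ is large, $M$ can belong to $\mathcal D$ only with $e=\pm\nu$, and the median is then the second of the three numbers. We fix such a $K$. Then
\begin{equation}\label{EM}
E(M)=\big(|t|-Kt'\|D^2d\|\big)^+H(\nu)=\tfrac83|t|\cH+O(\omega^2).
\end{equation}

\medskip\noindent{\bf The barriers.} We place the profile on surfaces parallel to $\Gamma$, in the spirit of \cite{ESS}. The function $g'^2(1-\frac83|g|)$ has integral zero on each half-line. Hence
$$w(\zeta)=g'(\zeta)\int_0^\zeta\frac1{g'(z)^2}\Big(\int_0^zg'^2\big(1-\tfrac83|g|\big)\Big)dz$$
is of class $C^2$ and satisfies
$$w''+f'(g)w=g'-\tfrac83|g''|,\qquad|w|+|w'|+|w''|\le C(1+|\zeta|)g' .$$
Fix $\theta\in C_c^\infty(-4,4)$ equal to $1$ on $[-3,3]$. For $|\ell|\le\log R$ let $\zeta=d-\ell$ and
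$$v_\ell=\theta(\zeta/\Lambda)\big(g(\zeta)+\cH w(\zeta)\big)+\big(1-\theta(\zeta/\Lambda)\big)\sign\zeta .$$
Where $|\zeta|\geq3\Lambda$, the function $v_\ell-\sign\zeta$ and its first two derivatives are $O(\omega^3)$. Where $|\zeta|\le3\Lambda$,
$$D^2v_\ell=(g''+\cH w'')\,\nu\otimes\nu+g'D^2d+O(\omega^2),\qquad|g''+\cH w''|\le2g' .$$
So (\ref{EM}) gives
\begin{align*}
F(D^2v_\ell)+f(v_\ell)&=\cH\big(w''+f'(g)w-g'+\tfrac83|g''|\big)-(\zeta+\ell)\mathcal Ag'+O(\omega^2)\\
&=-\ell\mathcal Ag'+O(\omega^2),
\end{align*}
with constants independent of $\ell$. For $\ell>0$ we obtain, in all of $\R^5$,
$$F(D^2v_\ell)+f(v_\ell)\le\big(C_0-c_0\ell g'(\zeta)\big)\omega^2,$$
and the symmetric lower bound for $v_{-\ell}$. Take $K_1=C_0+1$ and $\ell=3K_1/c_0$. Since $f'(g)=3g'-1$ and $D^2(\omega^2)=O(\omega^4)$, for $R$ large the functions
$$\overline u=v_\ell+K_1\omega^2,\qquad\underline u=v_{-\ell}-K_1\omega^2$$
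are a supersolution and a subsolution of $F(D^2u)+f(u)=0$. Where $|\zeta|\le3\Lambda$ we have $|\cH w|\le C\omega\Lambda g'$, and $\omega\Lambda$ is small. Therefore
\begin{equation}\label{sand}
\begin{array}{c}
g(d-\ell-1)\le\overline u\le g(d-\ell+1)+2K_1\omega^2,\\[2pt]
g(d+\ell-1)-2K_1\omega^2\le\underline u\le g(d+\ell+1).
\end{array}
\end{equation}

\medskip\noindent{\bf The solution.} Let $\mathcal P=\{(k',k_5):k_5\geq|k'|\sup|\nabla h|\}$. Since $\Gamma$ is a Lipschitz graph, $d(\cdot+k)\geq d$ for $k\in\mathcal P$, and $d(\cdot+Te_5)\geq d+2\ell+2$ for some $T$. By (\ref{sand}),
$$u_0=\max\Big(-1,\ \sup_{k\in\mathcal P}\underline u(\cdot-k)\Big)\ \le\ u^0=\min\big(1,\ \overline u(\cdot+Te_5)\big).$$
These are a Lipschitz subsolution and supersolution. Define $u_{j+1}$ as the bounded solution of
$$F(D^2u_{j+1})-u_{j+1}=-f(u_j)-u_j .$$
The function $f(u)+u$ is nondecreasing on $[-1,1]$. By Proposition \ref{visc}, the sequence $u_j$ increases to a $C^{1,\beta}$ solution $u$ with $u_0\le u\le u^0$. By comparison, each $u_j$ is nondecreasing in the directions of $\mathcal P$, and so is $u$.

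The limit of $u$ as $y\to+\infty$ is a solution whose infimum $m$ lies in $[1-2K_1R^{-2},1]$, by (\ref{sand}). A limit of its translates attains the minimum $m$, so $f(m)\le0$ and $m=1$. The same argument applies as $y\to-\infty$, and (\ref{lim}) holds. Parts 3 and 4 of Proposition \ref{visc}, applied to difference quotients and their limit, give $\partial_5u>0$. Hence $|u|<1$, and the level sets are Lipschitz graphs.

By (\ref{sand}), the zero set of $u$ stays at bounded distance from $\Gamma$. As $h$ is even and unbounded, it is not at bounded distance from an affine function. So $u$ is not one-dimensional. \qed

\end{document}
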